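\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\N{\mathcal{N}}
\def\ep{\epsilon}
\def\into{\hookrightarrow}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title{Coarse distance from convex bodies to ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By John's theorem, every convex body in $\R^{2n}$ lies within coarse symplectic Banach--Mazur distance $\frac12\log(2n)$ of an ellipsoid. Usher asked whether this bound can be improved. We prove that its order of growth is optimal, even for centrally symmetric bodies, and even if all convex toric domains are allowed in place of ellipsoids. Thus there is no dimension-free symplectic John theorem. The obstruction is a gap, polynomial in $n$, between higher capacities with rational and with mod $p$ coefficients. The same examples show that the Gutt--Hutchings axioms, imposed on convex bodies, do not determine the capacities, which answers a question of Hutchings.
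\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
Several symplectic estimates for convex bodies were first obtained from John's ellipsoid \cite{John} and were later freed from their dependence on the dimension. Viterbo's volume--capacity inequality \cite{Vit} holds with a universal constant, by Artstein-Avidan, Milman and Ostrover \cite{AMO}. For centrally symmetric bodies, Gluskin and Ostrover \cite{GO} showed that the Ekeland--Hofer--Zehnder and cylindrical capacities agree up to a factor $4$. Moreover, non-linear symplectic maps can do far better than linear ones. Examples are Guth's embeddings \cite{Guth}, the balls in rotated cubes in \cite{GO}, and the balls in polar products in the recent preprint \cite{OAI}. One may therefore hope that John's theorem itself becomes dimension-free when non-linear maps are allowed.

To make this precise, write $U\into V$ if the interior of $U$ embeds symplectically into $V$. The \emph{coarse distance}, due to Ostrover and Polterovich, is
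\[
d_c(U,V)=\inf\{\log\lambda\ge 0\mid \lambda^{-1}U\into V\into\lambda U\},
\]
where $\lambda U$ is the usual dilation. As in Dardennes, Gutt, Ramos and Zhang \cite{DGRZ}, for two families of domains we put
\[
\sigma(\mathcal U,\mathcal V)=\sup_{U\in\mathcal U}\,\inf_{V\in\mathcal V}d_c(U,V).
\]
Let $\mathcal C_{2n}$ be the family of convex bodies in $\R^{2n}=\C^n$, and let $\mathcal E_{2n}$ be the family of symplectic ellipsoids. The theorems of John and Williamson give the \emph{symplectic John theorem} \cite{Ush,DGRZ},
\begin{equation}\label{john}
\sigma(\mathcal C_{2n},\mathcal E_{2n})\le\tfrac12\log(2n).
\end{equation}
Usher \cite{Ush} uses the multiplicative distance $e^{4d_c}$, for which the bound is $(2n)^2$, and he asks whether it can be lowered. We answer the asymptotic form of his question.

\begin{question}\label{q}
What is the order of growth of $\sigma(\mathcal C_{2n},\mathcal E_{2n})$? In particular, is it bounded?
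\end{question}

To our knowledge, no lower bound tending to infinity was known. Positive lower bounds follow from the results of Gutt and Ramos on polydisks \cite{GR}, and from the counterexample of Haim-Kislev and Ostrover to Viterbo's conjecture \cite{HKO}. Very recently, Hind and Zhang \cite{HiZ} found a convex domain in $\R^4$ at positive distance from all convex and concave toric domains.

Recall that a \emph{convex toric domain} is a set
\[
X_\Omega=\{z\in\C^n\mid(\pi|z_1|^2,\dots,\pi|z_n|^2)\in\Omega\},\qquad \Omega\subset[0,\infty)^n,
\]
for which $\{x\in\R^n\mid(|x_1|,\dots,|x_n|)\in\Omega\}$ is a convex body. Such domains are convex, and they include all ellipsoids and polydisks. Here is our answer to Question \ref{q}.

\begin{thm}\label{main}
There is a constant $c>0$ such that for every $n\ge2$ some centrally symmetric convex body $K\subset\R^{2n}$ satisfies
\[
e^{4d_c(K,X)}\ge c\,\frac{n^{1/5}}{\log n}
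\]
for every convex toric domain $X$. In particular,
\[
\left(\tfrac1{20}-o(1)\right)\log n\le\sigma(\mathcal C_{2n},\mathcal E_{2n})\le\tfrac12\log(2n).
\]
\end{thm}

So Usher's bound $(2n)^2$ cannot be replaced by $n^{o(1)}$. We do not determine the best power of $n$, and we do not improve the upper bound \eqref{john}.

\medskip
\noindent\textbf{Method.} The strategy is that of \cite{DGRZ}. One supposes that a domain is squeezed between two dilates of an unknown ellipsoid, and derives incompatible conditions on that ellipsoid from different capacities. In \cite{DGRZ} the domain is a non-convex toric domain in $\R^4$ whose volume is spread over many scales, and the conditions come from ECH capacities and volume. Three points are different here.

(i) The domain is itself convex, and the dimension is large.

(ii) The two conditions come from one capacity, computed over two fields. The field makes no difference for an ellipsoid, provided that its characteristic is zero or large.

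(iii) The quantity spread over many scales is torsion. We place a lens space in the polar body so that each single scale sees little of it. Then taking the convex hull creates no rational class that could replace its mod $p$ class.

\subsection{Convex bodies with large torsion}
For a convex body $K$ and a field $\F$, let $c_k^\F(K)$ be the $k$-th Ekeland--Hofer spectral invariant \cite{EH87} of Clarke's dual functional, with coefficients in $\F$. The definition is recalled in Section \ref{sec-cap}. It gives $c_k^\F(\lambda K)=\lambda^2c_k^\F(K)$. We use two more properties: $c_k^\F$ is monotone under symplectic embeddings (Proposition \ref{mono}), and $c_k^\Q=c_k^{\F_p}$ on convex toric domains if $p>k$ (Proposition \ref{toric}).

Let $B(a)=\{z\in\C^n\mid\pi|z|^2\le a\}$. A body is \emph{circled} if it is invariant under multiplication by unit complex numbers. The following is the core of the paper.

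\begin{thm}\label{body}
There is a constant $C_0$ with the following property. Let $m\ge100$ be an integer, and put
\[
k=m^3+1,\qquad T_m=\frac{m}{30(1+\log m)}.
\]
Let $\mathcal S$ be a non-empty set of primes, all at most $P$, and let $n\ge C_0m^4(m+\log P)$. Then there is a circled convex body $K_{\mathcal S}\subset\C^n$, with $B(\frac12)\subset K_{\mathcal S}\subset B(m)$, such that
\begin{itemize}
\item[(a)] $c_k^{\F_p}(K_{\mathcal S})\le2$ for every $p\in\mathcal S$;
\item[(b)] $c_k^{\F}(K_{\mathcal S})\ge T_m$ if $\F=\Q$, or if $\F=\F_q$ for a prime $q>m$ not in $\mathcal S$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}] (Assuming Theorem \ref{body})
By decreasing $c$ we may assume that $n$ is large. Let $m=\lfloor(n/2C_0)^{1/5}\rfloor$, and choose a prime $p$ with $k<p\le2k$. Since $\log p\le m$, Theorem \ref{body} provides $K=K_{\{p\}}\subset\C^n$. If $X$ is a convex toric domain and $\lambda^{-1}K\into X\into\lambda K$, then Propositions \ref{mono} and \ref{toric} give
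\[
T_m\le c_k^\Q(K)\le\lambda^2c_k^\Q(X)=\lambda^2c_k^{\F_p}(X)\le\lambda^4c_k^{\F_p}(K)\le2\lambda^4 .
\]
Hence $e^{4d_c(K,X)}\ge T_m/2\ge c\,n^{1/5}/\log n$.
\end{proof}

\begin{rmk}
The inclusions $B(\frac12)\subset K\subset B(m)$ give a ball $X$ with $e^{4d_c(K,X)}\le2m$. So for this body, no choice of ellipsoid and of embeddings gains more than a factor $O(\log m)$ over inclusions of round balls.
\end{rmk}

\begin{rmk}\label{rmk-mat}
Matijevi\'c \cite[Theorem A]{Mat}, building on Abbondandolo and Kang \cite{AK}, identifies $c_k^\F$ with the Gutt--Hutchings capacity \cite{GH} over $\F$. The proof there is written for $\F_2$, and the result is stated to hold for all fields. Since other fields are essential here, we prove monotonicity directly, and none of our theorems depends on this identification.

With the identification over $\Q$, Theorem \ref{main} extends to concave toric domains $X$. Indeed, by \cite[Theorem 1.14]{GH}, such an $X$ contains an ellipsoid $E$ with the same $k$-th Gutt--Hutchings capacity, and one puts $E$ in the middle of the above chain of inequalities.
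\end{rmk}

\begin{rmk}
Dependence on coefficients has been studied by Kawamoto and Shelukhin \cite{KS} for Hamiltonian spectral invariants, and by Deutsch \cite{Deu} for capacities of convex domains, also through Clarke duality. Multiply covered orbits cause such a dependence already for ellipsoids, when $k$ is large compared with $p$. We need it in the range $k<p$, where ellipsoids show none. The idea of repeating torsion at many scales is inspired by Pontryagin's compacta, whose cohomological dimension depends on the field \cite{Pon}.
\end{rmk}

\subsection{Two further consequences}
The capacities $c_1,c_2,\dots$ of Gutt and Hutchings satisfy four axioms \cite[Theorem 1.1]{GH}:
\begin{itemize}
\item $c_j(\lambda X)=\lambda^2c_j(X)$;
\item $c_1(X)\le c_2(X)\le\dots<\infty$;
\item $c_j(X)\le c_j(X')$ if $X\into X'$;
\item if $\partial X$ is smooth and non-degenerate, then $c_j(X)$ is the action of a closed Reeb orbit of Conley--Zehnder index $2j+n-1$.
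\end{itemize}
As reported in \cite[Section 1]{GR}, Hutchings asked whether these axioms characterize the capacities for convex domains. Gutt and Ramos showed that prescribing the values on ellipsoids, which is a weaker requirement, does not. We show that the axioms leave a polynomial ambiguity.

\begin{thm}\label{axioms}
For all large $n$ there are two sequences $(c_j)$ and $(c_j')$ of positive functions on $\mathcal C_{2n}$ which satisfy the four axioms and agree on all convex toric domains, but for which
\[
c_k(K)\ge c\,\frac{n^{1/5}}{\log n}\,c_k'(K)
\]
for some $k\le n$ and some smooth $K\in\mathcal C_{2n}$. Here $c>0$ is universal.
\end{thm}

In this statement the axioms are imposed on convex bodies. We do not know whether $(c_j')$ extends to all star-shaped domains with the fourth axiom intact.

By varying $\mathcal S$ we also obtain a symplectic analogue of Pisier's theorem on the metric entropy of the Banach--Mazur compactum \cite{Pis}.

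\begin{thm}\label{entropy}
For every $r>0$ there are $m,b_1,b_2>0$ with the following property. Let $N_n$ be the largest number of convex bodies between $B(\frac12)$ and $B(m)$ in $\R^{2n}$ whose pairwise coarse distances are at least $r$. Then $b_1n\le\log\log N_n\le b_2n$ for all large $n$.
\end{thm}

\section{Capacities with coefficients in a field}\label{sec-cap}

\subsection{Definition}
For an $S^1$-space $Y$, let $e\in H^2_{S^1}(Y;\F)$ be the pull-back of the generator of $H^2(BS^1;\F)$ to singular Borel cohomology. We use two standard facts, which underlie the index of Fadell and Rabinowitz \cite{FR}.
\begin{itemize}
\item[(I1)] If $e^j\ne0$ on $Y$, then $e^j\neq0$ on some compact invariant subset of $Y$, and on the target of any continuous equivariant map from $Y$.
\item[(I2)] If $S^1$ acts on $\C^j$ with weights $w_1,\dots,w_j$, then the kernel of $\F[e]\to H^*_{S^1}(\C^j\setminus0;\F)$ is generated by $w_1\cdots w_j\,e^j$.
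\end{itemize}

Let $\mathcal L$ be the Banach space of continuous loops $u:\R/\Z\to\C^n$ of mean zero. The circle acts by translating time, so that the Fourier coefficient $\hat u(l)$ has weight $l$. Hermitian products are linear in the first variable. For a convex body $K$ put
\[
\|\xi\|_K=\sqrt\pi\,\max_{z\in K}\re\langle z,\xi\rangle,\qquad
\ell_K(u)=\int_0^1\|u\|_K\,dt,\qquad
\A(u)=\sum_{l\ne0}\frac{|\hat u(l)|^2}{l}.
\]
Then $\ell_K$ is unchanged by translations of $K$, and $\A(u)/4\pi$ is the symplectic area enclosed by a primitive of $u$. Define
\begin{gather*}
\Lambda_T(K)=\{u\in\mathcal L\mid\ell_K(u)^2<T\A(u)\},\\
c_k^\F(K)=\inf\{T>0\mid e^{k-1}\ne0\text{ in }H^*_{S^1}(\Lambda_T(K);\F)\}.
\end{gather*}

We will reparametrize loops as follows. Given a positive continuous function $w$ on $\R/\Z$, let $\varphi:\R\to\R$ satisfy $\varphi'=w/\int w$ and $\int_0^1(\varphi(t)-t)\,dt=0$. Put
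\begin{equation}\label{rep}
u^w=(u/\varphi')\circ\varphi^{-1}.
\end{equation}
The map $(u,w)\mapsto u^w$ is continuous and equivariant. It reparametrizes the primitive of $u$, so $u^w\in\mathcal L$ and $\A(u^w)=\A(u)$.

If $0\in\operatorname{int}K$, the cone over the usual sublevel set of Clarke's functional is
\[
\Lambda'_T(K)=\Big\{u\in\mathcal L\ \Big|\ \int_0^1\|u\|_K^2\,dt<T\A(u)\Big\}\subset\Lambda_T(K).
\]
For $w=\|u\|_K+\ep$ we have $\|u^w\|_K\le\ell_K(u)+\ep$ pointwise. So every compact invariant subset of $\Lambda_T(K)$ maps equivariantly to $\Lambda_T'(K)$. By (I1), either set may be used to define $c_k^\F(K)$.

\subsection{Monotonicity}

\begin{prop}\label{mono}
If $K\into K'$ are convex bodies, then $c_k^\F(K)\le c_k^\F(K')$ for every field $\F$.
\end{prop}

The proof adapts the invariance argument of Ekeland and Hofer \cite{EH89,EH90}. See \cite[Section 3]{BBLM} for a related comparison between the direct and the dual action functional.

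\begin{proof}
We shrink $K$ slightly, translate both bodies, and apply the extension after restriction principle \cite{EH89}. We may then assume that $0\in\operatorname{int}K$, and that there is a compactly supported Hamiltonian isotopy $(\psi_s)_{s\in[0,1]}$ fixing $0$, with $\psi_0=\mathrm{id}$ and $\psi_1(K)\subset\operatorname{int}K'$. In this proof we drop the factor $\sqrt\pi$ from $\|\cdot\|_K$ and $\|\cdot\|_{K'}$, which divides both capacities by $\pi$. Fix $0<T<c_k^\F(K)$ and $T'>c_k^\F(K')$. We must show that $T\le T'$.

\smallskip
\noindent\emph{Step 1: a minimax value.}
For a loop $x$ put $q(x)=\sum_l l|\hat x(l)|^2$, and let $x^+$ be its part with positive frequencies. For $u\in\mathcal L$ let $Iu$ be the loop with coefficients $\hat u(l)/l$, $l\neq0$. With $(\cdot,\cdot)$ the real $L^2$ product,
\begin{equation}\label{square}
q(x)=2(x,u)-\A(u)+q(x-Iu).
\end{equation}

Let $g$ be the gauge function of $K'$. Choose $b\notin\Z$ with $b|z|^2\ge T'g(z)^2+|z|^2$ for all $z$. Let $H=\chi\cdot b|z|^2$, where $\chi:\C^n\to[0,1]$ is smooth, vanishes near $\psi_1(K)$, and equals $1$ outside $K'$. Then $H\ge T'(g^2-1)$. Put
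\[
H_s=H\circ\psi_s,\qquad A_s(x)=q(x)-\int_0^1H_s(x)\,dt .
\]
Since $H_1$ vanishes near $K$, there is $\lambda\ge1$ with $H_1\le\lambda\dist(\cdot,K)^2$. For $0<\delta\le\frac14$ put
\[
\tilde H(z)=\lambda\dist(z,K)^2+\delta|z|^2,\qquad\tilde A(x)=q(x)-\int_0^1\tilde H(x)\,dt\le A_1(x).
\]
The functions $H_s$ and $\lambda\dist(\cdot,K)^2$ are bounded by a common multiple of $|z|^4$. By the Sobolev embedding $H^{1/2}\subset L^4$, there is $\rho>0$, independent of $s$ and $\delta$, such that
\begin{equation}\label{small}
A_s(x)\ge q(x)/2\ \text{ and }\ \tilde A(x)\ge q(x)/2\qquad\text{if $x=x^+$ and $q(x)\le\rho$.}
\end{equation}
We also require $R\sqrt{2\lambda\rho}<T$, where $R=\max_K|z|$.

Let $V=V^+\oplus V^-$ be the space of trigonometric polynomials of degree at most $N$, where $V^+$ has the frequencies $l>0$ and $V^-$ has the frequencies $l\le0$. Sublevel sets below are taken in $V$. Let $S=\{x\in V^+\mid q(x)=\rho\}$. Let $\alpha\in H^1_{S^1}(V^+,V^+\setminus S)$ be the coboundary of the function equal to $1$ inside $S$ and to $0$ outside. Let $\theta\in H^*_{S^1}(V^-,V^-\setminus0)$ be the Thom class, and put
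\[
\tau=\alpha\times\theta\in H^*_{S^1}(V,V\setminus S).
\]
Let $C_1=\max_{s,z}\big|H_s(z)-b|z|^2\big|$ and $X_0=V^-\cup\{q(x)-b\|x\|_2^2\le-C_1\}$. Every $A_s$ is non-positive on $X_0$, so $X_0$ misses $S$. Define
\[
\gamma_N(s)=\inf\{c>0\mid e^{k-1}\tau\ne0\text{ in }H^*_{S^1}(\{A_s<c\},X_0)\}.
\]
By \eqref{small}, $\gamma_N(s)\ge\rho/2$. Also $\gamma_N(s)\le\gamma_N(s')+\max|H_s-H_{s'}|$.

\smallskip
\noindent\emph{Step 2: $\gamma_N(0)\le T'$ for large $N$.}
By (I1) and truncation of Fourier series, for all large $N$ there is a compact invariant set $Z\subset\Lambda'_{T'}(K')\cap V$ on which $e^{k-1}\ne0$. For $u\in Z$ we have $(Iu)^+\ne0$. Let $\nu(u)$ be the positive multiple of $(Iu)^+$ which lies in $S$, and consider
\[
x=\iota(u,r,y)=r\nu(u)+y,\qquad r\ge0,\quad y\in V^-.
\]
There is $t\ge0$ with $x-I(tu)\in V^-$. By \eqref{square} and the Cauchy--Schwarz inequality,
\[
q(x)\le2t(x,u)-t^2\A(u)\le\frac{\max\{(x,u),0\}^2}{\A(u)}\le T'\int_0^1g(x)^2 .
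\]
Hence $A_0(x)\le T'$ and $q(x)-b\|x\|_2^2\le-\|x\|_2^2$. Let $D=[0,r_0]\times\{\|y\|_2\le r_0\}$ with $r_0$ large. Then $\iota$ maps $(Z\times D,Z\times\partial D)$ to $(\{A_0\le T'\},X_0)$. Up to sign, $\iota^*\tau$ is the Thom class of $Z\times D\to Z$. Therefore $\iota^*(e^{k-1}\tau)\ne0$, which proves the claim.

\smallskip
\noindent\emph{Step 3: $\gamma_N(1)\ge T$ for $N\ge4\lambda$.}
Put $\ep=2\delta R^2$, with $\delta$ so small that $16\lambda\ep<\rho$ and $2\ep<T$. For $x^+\in V^+$, the function $y\mapsto\tilde A(x^++y)$ is strongly concave on $V^-$. Let $f(x^+)$ be its maximum and $y(x^+)$ its maximum point. Put
\[
x=x^++y(x^+),\qquad u=\tfrac12\nabla\tilde H(x).
\]
These depend continuously and equivariantly on $x^+$. Maximality gives $\hat u(l)=l\hat x(l)$ for $-N\le l\le0$. Thus $u\in\mathcal L$ and
\[
q(x-Iu)\ge q\big(x^+-(Iu)^+\big)-\|u\|_2^2/N.
\]
By convexity, at each time $x$ maximizes $z\mapsto2\re\langle z,u\rangle-\tilde H(z)$. Compare with $z=z_0+u/2\lambda$, where $z_0\in K$ and $\re\langle z_0,u\rangle=\|u\|_K$. This gives
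\[
2\re\langle x,u\rangle-\tilde H(x)\ge2\|u\|_K+|u|^2/2\lambda-\ep.
\]
Writing $\ell=\ell_K(u)$, we conclude from \eqref{square} that
\begin{equation}\label{dual}
f(x^+)\ge2\ell-\A(u)+q\big(x^+-(Iu)^+\big)+\frac{\|u\|_2^2}{4\lambda}-\ep .
\end{equation}

Let $Y=\{f<T-\ep\}$ and $Y_0=\{f<\ep\}$. By \eqref{small}, $Y_0$ misses $S$. Consider the open subsets
\[
U_-=\{\ell<T\text{ or }u\in\Lambda_T(K)\},\qquad U_+=\{\ell>T\text{ or }u\in\Lambda_T(K)\}
\]
of $Y$. They have the following properties.
\begin{itemize}
\item They cover $Y$. Indeed, if $\ell=T$ and $u\notin\Lambda_T(K)$, then $\A(u)\le T$, and \eqref{dual} gives $f\ge T-\ep$.
\item Their intersection maps to $\Lambda_T(K)$, so $e^{k-1}$ vanishes on it.
\item The part of $Y_0$ inside $S$ lies in $U_-$. There $f\ge0$ by \eqref{small}, so $\int\tilde H(x)\le q(x)\le\rho$. As $|u|^2\le2\lambda\tilde H(x)$, we get $\ell\le R\sqrt{2\lambda\rho}<T$.
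\item The part of $Y_0$ outside $S$ lies in $U_+$. At a point of $Y_0\setminus U_+$ we have $\A(u)\le\ell^2/T\le\ell$. So \eqref{dual} gives
\[
q(x^+)\le2q\big(x^+-(Iu)^+\big)+2\|u\|_2^2\le16\lambda\ep<\rho.
\]
\end{itemize}
By the Mayer--Vietoris sequence, some class on $Y$ restricts to $e^{k-1}$ on $U_-$ and to $0$ on $U_+$. The coboundary of its restriction to $Y_0$ is $e^{k-1}\alpha$. Hence $e^{k-1}\alpha$ vanishes in $H^*_{S^1}(Y,Y_0)$, and its image in $H^*_{S^1}(V^+,Y_0)$ comes from $H^*_{S^1}(V^+,Y)$. Multiplying by $\theta$, we see that $e^{k-1}\tau$ vanishes on the pair
\[
(\hat Y,\hat Y_0)=\big(Y\cup(V\setminus V^+),\ Y_0\cup(V\setminus V^+)\big).
\]

Now consider the equivariant maps $h_t(x^++y)=x^++y-t\,y(x^+)$, $0\le t\le1$. By concavity and \eqref{small}, $\tilde A(x^++t\,y(x^+))>0$ for $x^+\in S$. So each $h_t$ maps $X_0$ into $V\setminus S$, and $h_1^*\tau=\tau$ in $H^*_{S^1}(V,X_0)$. Since $\tilde A\le A_1$, the map $h_1$ sends $(\{A_1<T-\ep\},X_0)$ to $(\hat Y,\hat Y_0)$. Thus $\gamma_N(1)\ge T-\ep$, and we let $\delta\to0$.

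\smallskip
\noindent\emph{Step 4: conclusion.}
For large $N$ the functions $\gamma_N$ are uniformly bounded and uniformly Lipschitz. A subsequence converges to a continuous function $\gamma$ with $\gamma(0)\le T'$ and $\gamma(1)\ge T$. As $b\notin\Z$, the gradient of $A_s|_V$ is proper. By the deformation lemma, $\gamma_N(s)$ is the value of $A_s|_V$ at a critical point $x_N$. For $|l|\le N$, the number $(l-b)\hat x_N(l)$ is the $l$-th Fourier coefficient of the uniformly bounded loop $\frac12\nabla H_s(x_N)-bx_N$. So $(x_N)$ is bounded in $H^1$, and a subsequence converges uniformly and in $H^{1/2}$ to a $1$-periodic orbit of $\pi H_s$.

Therefore $\pi\gamma(s)$ belongs to the action spectrum of $\pi H_s$. This set does not depend on $s$. It is nowhere dense, because the orbits lie in a compact set and the spectrum of a compactly supported Hamiltonian is nowhere dense \cite[Section 5.2]{HZ}. Hence $\gamma$ is constant, and $T\le T'$.
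\end{proof}

\subsection{Convex toric domains}
For $v\in[0,\infty)^n$ put $\|v\|_\Omega^*=\max_{x\in\Omega}\sum_iv_ix_i$, and let
\[
\kappa=\min\Big\{\|v\|_\Omega^*\ \Big|\ v\in\Z_{\ge0}^n,\ \sum_iv_i=k\Big\}.
\]
This is the formula of Gutt and Hutchings \cite{GH} for the $k$-th capacity of a convex toric domain over $\Q$. We check that it persists in large characteristic.

\begin{prop}\label{toric}
If $X=X_\Omega$ is a convex toric domain and $\F$ has characteristic zero or greater than $k$, then $c_k^\F(X)=\kappa$.
\end{prop}

\begin{proof}
We have $\|\xi\|_X=\max_{x\in\Omega}\sum_i\sqrt{x_i}\,|\xi_i|$. Let $v$ realize $\kappa$. The loops whose $i$-th coordinate has frequencies in $\{1,\dots,v_i\}$ form a representation of complex dimension $k$. On it, the Cauchy--Schwarz inequality gives
\[
\int_0^1\|u\|_X^2\le\kappa\sum_{v_i>0}\frac{\|u_i\|_2^2}{v_i}\le\kappa\,\A(u).
\]
By (I1) and (I2), $c_k^\F(X)\le\kappa$.

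Conversely, let $0<T<\kappa$, and choose $\beta>1$ with $\beta^2T<\kappa$. Take $u\in\Lambda_T(X)$, normalized by $\ell_X(u)=1$. Put $\ell_i=\int(|u_i|+\ep)$, where $\ep>0$ is independent of $u$ and so small that $\sum_i\ell_i\sqrt{x_i}\le\beta$ on $\Omega$. This strictly concave function of $x$ has a unique maximum point $x\in\Omega$. It has positive coordinates and depends continuously on $u$. For $v_i=\ell_i/\sqrt{x_i}$, the first order condition says that
\[
\|v\|^*_\Omega=\sum_iv_ix_i=\sum_i\ell_i\sqrt{x_i}\le\beta .
\]
Let $y_i$ be the reparametrization \eqref{rep} of $u_i$ with $w=|u_i|+\ep$, so that $|y_i|\le\ell_i$. For $l\ge1$ put
\[
z_{il}=\max\{\beta Tv_i-l,0\}\;\hat y_i(l).
\]
This is a continuous function of $u$ of weight $l$.

Let $r_i$ be the number of integers $l$ with $1\le l<\beta Tv_i$. Then $\|r\|_\Omega^*\le\beta^2T<\kappa$, so $\sum_ir_i<k$. Thus at most $k-1$ of the $z_{il}$ are non-zero, and these have $l<k$. If all of them vanished, we would have
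\[
\A(u)=\sum_i\A(y_i)\le\sum_i\frac{\ell_i^2}{\beta Tv_i}\le\frac1T,
\]
contrary to $u\in\Lambda_T(X)$.

Let $M=(k-1)!$, and fix distinct numbers $t_{il}$. By the Vandermonde determinant, the $k-1$ sums
\[
\sum_{i}\sum_{l<k}t_{il}^{\,j}\,z_{il}^{M/l},\qquad 0\le j\le k-2,
\]
have no common zero on $\Lambda_T(X)$. Each has weight $M$, which is invertible in $\F$. By (I1) and (I2), $e^{k-1}=0$ on $\Lambda_T(X)$.
\end{proof}

\section{Proof of Theorem \ref{body}}

The body $K_{\mathcal S}$ will be the intersection of a ball with finitely many cylinders. We first construct the normal vectors of these cylinders in a space of very large dimension, and then project them to $\C^n$. The letter $C$ denotes universal constants.

\subsection{Lens spaces at $m$ scales}
Let $\Sigma$ be the unit sphere of $\C^k$, let $\Gamma_p$ be the group of $p$-th roots of unity, and put
\[
\rho_j=3^{-j}P^{-2},\qquad0\le j\le m+1 .
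\]
Take a copy $\Sigma_p$ of $\Sigma$ for each $p\in\mathcal S$. For $x,y\in\Sigma_p$ let $d(x,y)=\min_{\zeta\in\Gamma_p}|x-\zeta y|$. For points in different copies let $d=\infty$.

Distinct elements of $\Gamma_p$ are at distance at least $4/P>3\rho_0$. So if $d(x,y)\le\rho_0$, the minimum is attained at a unique root $\zeta(x,y)$. For the same reason,
\begin{equation}\label{cocycle}
\zeta(x,y)\,\zeta(y,z)=\zeta(x,z)
\end{equation}
whenever the three points are pairwise at $d$-distance at most $\rho_0$.

Choose a finite set $\N_p\subset\Sigma_p$ such that every point of $\Sigma_p$ is at Euclidean distance less than $\rho_{m+1}$ from it, with $|\N_p|\le(3/\rho_{m+1})^{2k}$. The disjoint union $\N$ of these sets satisfies
\begin{equation}\label{count}
\log|\N|\le Cm^3(m+\log P).
\end{equation}

\begin{lem}\label{gram}
There are vectors $v_a$, $a\in\N$, in some $\C^N$ such that for all $a,b\in\N$,
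\[
\Big|\langle v_a,v_b\rangle-\frac1m\sum_{\substack{1\le j\le m\\ d(a,b)\le\rho_j}}\zeta(a,b)\Big|\le\frac3m .
\]
\end{lem}

\begin{proof}
We use orthogonal subspaces for different primes, so it suffices to treat one $p$. Let $g(r)=\frac1m\sum_{j=1}^m\exp(-r^2/\rho_j^2)$. Gaussian kernels are positive definite. Hence there are real vectors $\phi(x)$, $x\in\Gamma_p\N_p$, with $\langle\phi(x),\phi(y)\rangle=g(|x-y|)$. Put $v_a=p^{-1/2}\sum_{\zeta\in\Gamma_p}\bar\zeta\,\phi(\zeta a)$. Then
\[
\langle v_a,v_b\rangle=\sum_{\zeta\in\Gamma_p}\zeta\,g(|a-\zeta b|).
\]
Use $1-\exp(-t)\le t$ for the terms with $\rho_j\ge r$, and $\exp(-t)\le1/t$ for the others. Summing two geometric series, we get
\[
\Big|g(r)-\frac1m\,\#\{1\le j\le m\mid r\le\rho_j\}\Big|\le\frac9{4m}.
\]
Apply this to a root $\zeta$ with $|a-\zeta b|=d(a,b)$. Every other root has $|a-\zeta b|\ge2/P$, and together these contribute at most $Pg(2/P)\le1/(32m)$.
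\end{proof}

Let $\B=\{\mu\in\C^\N\mid\sum_a|\mu_a|\le1\}$, and let $L\mu=\sum_a\mu_av_a$. The next two lemmas describe the part of $\B$ where $|L\mu|$ is large. The first will show that it has large index mod $p$.

\begin{lem}\label{lens}
For each $p\in\mathcal S$ there is a continuous $\Gamma_p$-equivariant map $\mu^p:\Sigma_p\to\B$ with $|L\mu^p(x)|^2\ge1-3/m$ for all $x$.
\end{lem}

\begin{proof}
Let $\lambda_a(x)$ be the numbers $\max\{\rho_{m+1}-d(x,a),0\}$, divided by their sum. Put $\mu^p_a(x)=\lambda_a(x)\zeta(x,a)$, understood as $0$ when $\lambda_a(x)=0$. This map is continuous and equivariant. If $\lambda_a\lambda_b\ne0$, then $d(a,b)\le\rho_m$, and \eqref{cocycle} gives $\mu^p_a\,\overline{\mu^p_b}\,\zeta(a,b)=\lambda_a\lambda_b$. Now expand $|L\mu^p|^2$ and apply Lemma \ref{gram}.
\end{proof}

The second lemma will show that the rational index is small. The idea is that if $|L\mu|$ is large, then at some scale part of $\mu$ forms a few well separated clusters. Each cluster has a non-zero complex weight, defined up to a root of unity. Power sums of these weights remove both this ambiguity and the ordering of the clusters. Let $M$ be the product of the primes in $\mathcal S$.

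\begin{lem}\label{cluster}
There are continuous functions $\Phi_{j,r}:\B\to\C$, $1\le j,r\le m$, such that
\begin{itemize}
\item[(i)] $\Phi_{j,r}(\eta\mu)=\eta^{Mr}\Phi_{j,r}(\mu)$ for every unit complex number $\eta$;
\item[(ii)] if $\Phi_{j,r}(\mu)=0$ for all $j$ and $r$, then $|L\mu|^2\le8/m$.
\end{itemize}
\end{lem}

\begin{proof}
For $a\in\N$ and $1\le j\le m$, define the following continuous functions of $\mu$:
\begin{align*}
F_j(a)&=\sum_{b:\ d(a,b)\le\rho_j}\zeta(b,a)\,\mu_b,\\
w_j(a)&=\sum_{b:\ \rho_{j+1}<d(a,b)\le\rho_{j-1}}|\mu_b|,\\
\chi_j(a)&=\max\{|F_j(a)|-2w_j(a)-1/m,\ 0\},\\
G_j(a)&=\sum_{b:\ d(a,b)\le2\rho_{j+1}}\chi_j(b)\,\zeta(b,a)\,F_j(b).
\end{align*}
Put
\[
\Phi_{j,r}=\sum_{a\in\N}\chi_j(a)\,G_j(a)^{Mr}.
\]
The functions $w_j$ and $\chi_j$ are invariant, while $F_j$ and $G_j$ have weight one. This proves (i).

For fixed $a$, each $b$ occurs in at most two of the sums $w_j(a)$. Hence $\sum_jw_j(a)\le2$. If all $\chi_j(a)$ vanish, Lemma \ref{gram} gives
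\[
|L\mu|^2\le\frac1m\sum_a|\mu_a|\sum_{j=1}^m|F_j(a)|+\frac3m\le\frac{4+1}{m}+\frac3m=\frac8m .
\]
To prove (ii), it remains to fix $j$ such that some $\chi_j(a)$ is positive, and to find $r$ with $\Phi_{j,r}\ne0$.

Write $\rho=\rho_{j+1}$, so that $\rho_j=3\rho$ and $\rho_{j-1}=9\rho\le\rho_0$. Call $a$ \emph{active} if $\chi_j(a)>0$. Call $\{b\mid d(a,b)\le\rho\}$ the \emph{core} of $a$, and $\{b\mid\rho<d(a,b)\le9\rho\}$ its \emph{shell}. The mass of a set is the sum of $|\mu_b|$ over it, so the shell has mass $w_j(a)$. If $a$ is active, the mass $s(a)$ of its core satisfies
\begin{equation}\label{core}
s(a)\ge|F_j(a)|-w_j(a)>w_j(a)+1/m .
\end{equation}

Suppose that $a,a'$ are active and $2\rho<d(a,a')\le8\rho$. Then the core of each lies in the shell of the other, and \eqref{core} gives
\[
w_j(a)\ge s(a')>w_j(a')\ge s(a)>w_j(a),
\]
which is absurd. It follows that $d(a,a')\le2\rho$ is an equivalence relation on active points. Inequivalent active points have disjoint cores. By \eqref{core}, there are fewer than $m$ equivalence classes.

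Let $a,a'$ be equivalent. By \eqref{cocycle},
\[
\zeta(a',a)F_j(a')=\sum_{b:\ d(a',b)\le3\rho}\zeta(b,a)\,\mu_b .
\]
The balls of radius $3\rho$ about $a$ and $a'$ both contain the core of $a$, and both lie in the union of its core and shell. Therefore
\[
|\zeta(a',a)F_j(a')-F_j(a)|\le w_j(a)<|F_j(a)| .
\]
So the non-zero terms of $G_j(a)$, which are indexed by the class of $a$, lie in one open half-plane bounded by a line through $0$. Hence $G_j(a)\ne0$. Moreover, \eqref{cocycle} gives $G_j(a')=\zeta(a,a')G_j(a)$, so $G_j^M$ is constant on each class.

Collecting equal values, we obtain $\Phi_{j,r}=\sum_{i=1}^ht_iz_i^r$ for all $r$. Here $1\le h<m$, the $t_i$ are positive, and the $z_i$ are distinct and non-zero. By the Vandermonde determinant, these sums cannot vanish for all $r=1,\dots,h$.
\end{proof}

\subsection{Projection to $\C^n$}
We use a random projection of Johnson--Lindenstrauss type, in the form of the matrix deviation inequality \cite[Theorem 9.1.1]{Ver}. It states that for an $n\times N$ matrix $G$ of independent real standard Gaussians and a bounded set $Y\subset\R^N$,
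\[
\mathbb E\sup_{y\in Y}\big||Gy|-\sqrt n\,|y|\big|\le C\;\mathbb E\sup_{y\in Y}|\langle\mathbf g,y\rangle|,
\]
where $\mathbf g$ is a standard Gaussian vector in $\R^N$.

Take $Y=\re L(\B)$, which is also the set of imaginary parts of $L(\B)$. Since $|v_a|^2\le1+3/m$, the right side is at most $C\,\mathbb E\max_a|\langle\mathbf g,v_a\rangle|\le C\sqrt{\log|\N|}$. We regard $G/\sqrt n$ as a complex linear map and apply the inequality to real and imaginary parts. By \eqref{count}, if $C_0$ is large enough, we obtain a complex linear map $\Pi:\C^N\to\C^n$ with
\begin{equation}\label{proj}
\big||\Pi L\mu|-|L\mu|\big|\le m^{-1/2}\qquad\text{for all }\mu\in\B .
\end{equation}
Define
\[
K=K_{\mathcal S}=B(m)\cap\bigcap_{a\in\N}\{z\in\C^n\mid\pi|\langle z,\Pi v_a\rangle|^2\le1\}.
\]
This is a circled convex body. By duality, the unit ball of the norm $\|\cdot\|_K$ is
\[
D=\operatorname{conv}\big(\Pi L(\B)\cup\{|\xi|\le m^{-1/2}\}\big).
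\]
Since $m\ge100$, \eqref{proj} gives $|\Pi v_a|^2\le2$. Hence $B(\frac12)\subset K$ and $|\xi|^2\le2\|\xi\|_K^2$ for all $\xi$.

\subsection{The two estimates}

\begin{proof}[Proof of (a)]
For $x\in\Sigma_p$ let $\xi(x)=\Pi L\mu^p(x)\in D$. By Lemma \ref{lens} and \eqref{proj},
\[
|\xi(x)|\ge\sqrt{1-3/m}-m^{-1/2}>2^{-1/2}.
\]
The loop $u_x(t)=\exp(2\pi it)\,\xi(x)$ has $\ell_K(u_x)\le1$ and $\A(u_x)>\frac12$. So $x\mapsto u_x$ is a $\Gamma_p$-equivariant map $\Sigma_p\to\Lambda_2(K)$. It induces a ring homomorphism
\[
H^*_{S^1}(\Lambda_2(K);\F_p)\longrightarrow H^*_{\Gamma_p}(\Sigma_p;\F_p)=H^*(S^{2k-1}/\Gamma_p;\F_p).
\]
This sends $e$ to the standard degree two class of the lens space, whose $(k-1)$-st power is non-zero. Therefore $c_k^{\F_p}(K)\le2$.
\end{proof}

\begin{proof}[Proof of (b)]
For $\xi\in D$ let $\mu(\xi)\in\B$ minimize
\[
|\xi-\Pi L\mu|^2+\frac1m\sum_a|\mu_a|^2 .
\]
By strict convexity the minimizer is unique. Hence it is continuous in $\xi$, and $\mu(\eta\xi)=\eta\mu(\xi)$ for $|\eta|=1$. Every point of $D$ lies within $m^{-1/2}$ of $\Pi L(\B)$, so the minimum is at most $2/m$. If all $\Phi_{j,r}$ vanish at $\mu(\xi)$, then Lemma \ref{cluster} and \eqref{proj} give
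\begin{equation}\label{short}
|\xi|^2\le\frac{(\sqrt2+1+\sqrt8)^2}{m}\le\frac{28}m .
\end{equation}

Let $u\in\Lambda'_{T_m}(K)$, normalized by $\int\|u\|_K^2=1$. Since $K$ is circled, $\|\hat u(l)\|_K\le\ell_K(u)\le1$, that is, $\hat u(l)\in D$ for all $l$. Also $\sum_l|\hat u(l)|^2\le2$. Consider the $m^3$ continuous functions
\[
u\longmapsto\Phi_{j,r}\big(\mu(\hat u(l))\big),\qquad1\le j,r,l\le m .
\]
If all of them vanished at $u$, then \eqref{short} would give
\[
\A(u)\le\frac{28}m\sum_{l=1}^m\frac1l+\frac1m\sum_{l>m}|\hat u(l)|^2\le\frac{30(1+\log m)}m=\frac1{T_m},
\]
contrary to $u\in\Lambda'_{T_m}(K)$. So these functions define an equivariant map from $\Lambda'_{T_m}(K)$ to $\C^{k-1}\setminus0$. The weights $Mrl$ are invertible in $\F$. By (I1) and (I2), $e^{k-1}=0$ on $\Lambda'_{T_m}(K)$, and therefore $c_k^\F(K)\ge T_m$.
\end{proof}

\section{Proofs of Theorems \ref{axioms} and \ref{entropy}}

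\begin{proof}[Proof of Theorem \ref{axioms}]
Let $m,k,p$ and $K$ be as in the proof of Theorem \ref{main}. Put $c_j=c_j^\Q$ and
\[
c_j'=\begin{cases}\min\{c_j^\Q,\,c_j^{\F_p}\}&\text{if }j\le k,\\ c_j^\Q&\text{if }j>k.\end{cases}
\]
By Proposition \ref{toric}, the two sequences agree on convex toric domains. By comparison with balls they are positive and finite. The first three axioms follow from the definition and from Proposition \ref{mono}, and they imply continuity in the Hausdorff metric. Theorem \ref{body} gives $c_k(K)\ge\frac12T_m\,c_k'(K)$, and we may replace $K$ by a smooth approximation.

It remains to check the fourth axiom for $c_j^\F$, when $\F=\Q$, or when $\F=\F_p$ and $j<p$. A smooth non-degenerate convex body $X$ is a $C^\infty$ limit of non-degenerate ones with positive curvature. Along a subsequence, closed orbits of bounded action converge, and so do their indices. So we may assume that $\partial X$ has positive curvature.

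We use the equivariant Morse theory of Clarke's functional \cite{EH87,Eke,AK}. A closed Reeb orbit $\gamma$ of multiplicity $d$ gives a non-degenerate critical circle with isotropy $\Z/d$. Its critical value is the action of $\gamma$, and its Morse index is $i(\gamma)=\mathrm{CZ}(\gamma)-n-1$. For $T>0$ and small $\ep$,
\[
H^*_{S^1}\big(\Lambda'_{T+\ep}(X),\Lambda'_{T-\ep}(X);\F\big)\cong\bigoplus_{\gamma\text{ of action }T}H^{*-i(\gamma)}(\Z/d;\F_\gamma),
\]
where $\F_\gamma$ is $\F$ twisted by the orientation character of the negative space. Convexity also gives the iteration inequality $\mathrm{CZ}(\gamma)\ge2d+n-1$; see \cite{GG}.

For $T=c_j^\F(X)$, the left side is non-zero in degree $2j-2$. An orbit contributing to it has $2d-2\le i(\gamma)\le2j-2$. Thus $d\le j$, and $d$ is invertible in $\F$. The cohomology of $\Z/d$ is then concentrated in degree zero. Hence $i(\gamma)=2j-2$, that is, $\mathrm{CZ}(\gamma)=2j+n-1$.
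\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
Fix $m\ge100$ with $\frac12\log(T_m/2)\ge r$, and define $P$ by $\log P=n/(2C_0m^4)$. For large $n$ we have $\log P\ge m$, and there are at least $\sqrt P$ primes in $(m,P]$. Theorem \ref{body} gives a body $K_{\mathcal S}\subset\C^n$ for each non-empty set $\mathcal S$ of these primes. If $p\in\mathcal S\setminus\mathcal S'$, then
\[
c_k^{\F_p}(K_{\mathcal S})\le2\qquad\text{and}\qquad c_k^{\F_p}(K_{\mathcal S'})\ge T_m .
\]
By Proposition \ref{mono}, $d_c(K_{\mathcal S},K_{\mathcal S'})\ge r$. Hence $N_n\ge2^{\sqrt P}-1$, which is the lower bound.

For the upper bound, consider the logarithms of the support functions of the bodies between $B(\frac12)$ and $B(m)$. On the unit sphere they are bounded and Lipschitz, with constants depending only on $m$. Rounding their values on a fine net divides the bodies into at most $\exp(b^n)$ classes, with $b=b(m,r)$, so that these functions differ by at most $r/2$ within each class. Two bodies in one class are at coarse distance at most $r/2$, by inclusion. Therefore $N_n\le\exp(b^n)$.
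\end{proof}

\end{document}
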